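# On the Rate and Complexity of Quantum State Redistribution by Polarization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polarization is applied to quantum state redistribution. For any $\alpha>0$ and $\beta<\frac12$, $N$ copies of an arbitrary pure state can be redistributed with $O(N^{1+\alpha})$ gates and error $O(2^{-N^\beta})$, at qubit and ebit rates that approach the optimal ones polynomially fast. It follows that $N$ uses of any quantum channel can be simulated on arbitrary inputs, at the optimal rate, with $O(N^{1+\alpha})$ gates.

## I. Introduction

On classical channels, polar codes reach capacity with near-linear complexity [1]. Their error probability falls like $2^{-N^\beta}$ for every $\beta<\frac12$ [2], and their gap to capacity falls polynomially [3], [4]. This paper obtains guarantees of all three kinds for *state redistribution*, the quantum coding problem that contains compression, state merging and state splitting as special cases. We first describe the problem and fix notation.

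Let $\psi$ be a pure state of finite-dimensional systems $A,C,B,R$. Alice holds $A$ and $C$, Bob holds $B$, and neither has access to $R$. Given $N$ copies of $\psi$ and a supply of ebits $\Phi$, they must move the copies of $C$ to Bob, with Alice sending qubits. The *error* of a protocol is the Euclidean distance of its final state from the intended one, which consists of $\psi^{\otimes N}$, the leftover ebits and blank ancillas. Devetak and Yard [5] showed that the optimal numbers of qubits sent and of net ebits consumed, per copy, are

$$Q=\tfrac12\big[H(C|B)+H(C|A)\big]=\tfrac12 I(C;R|B),\qquad E=\tfrac12\big[H(C|B)-H(C|A)\big].\tag{1}$$

A companion result is the quantum reverse Shannon theorem [6], [7]. With shared entanglement, many uses of a channel $\mathcal N$ can be simulated on arbitrary inputs by sending $\frac12C_E(\mathcal N)$ qubits per use, and no fewer. Here $C_E(\mathcal N)$ is the largest mutual information between the output and a purification of the input. The known proofs of both theorems obtain part of the protocol from Uhlmann's theorem, which supplies no efficient circuit.

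Logarithms are to base 2, $\|\cdot\|$ is the operator norm, and $\|\cdot\|_p$ is a Schatten norm. Circuits consist of arbitrary one- and two-qubit gates.

### A. A channel transform

A *binary channel* is a pair of states $W=(\sigma_0,\sigma_1)$. Let $I(W)$ be its Holevo information for uniform input, and put $Z(W)=\|\sqrt{\sigma_0}\sqrt{\sigma_1}\|_1$ and $T(W)=\frac12\|\sigma_0-\sigma_1\|_1$. By [8], [9],

$$Z^2+T^2\le1,\qquad I\le\sqrt{1-Z^2}\le\sqrt{2T}.\tag{2}$$

Two pairs may be combined by the operations

$$(\sigma\boxminus\sigma')_u=\tfrac12\sum_x\sigma_{u\oplus x}\otimes\sigma'_x,\qquad(\sigma\boxplus_a\sigma')_u=\sigma_{a\oplus u}\otimes\sigma'_u.\tag{3}$$

Let $W^-=W\boxminus W$, and let $W^+$ output a uniform bit $a$ together with the output of $W\boxplus_aW$. Then $I(W^-)+I(W^+)=2I(W)$, and

$$Z(W^+)=Z(W)^2,\quad Z(W^-)\le2Z(W),\quad T(W^-)=T(W)^2,\quad T(W^+)\le2T(W).\tag{4}$$

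The statements about $I$ and $Z$ are from [8]. Those about $T$ follow directly from (3).

### B. Polar coding

For $N=2^n$, let $G_N=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)^{\otimes n}$ over $\mathbb F_2$. We have $G_N^{-1}=G_N$ and $G_N^{\mathsf T}=JG_NJ$, where $J$ reverses the coordinates. Suppose $u$ is uniform and $uG_N$ is sent over $N$ copies of $W$. Let $W^{(i)}$ be the channel from $u_i$ to the outputs and $u_1^{i-1}$. We use two facts from [1], [8].

- For uniformly random $i$, $W^{(i)}$ is the channel $W_n$ obtained from $W$ by $n$ steps, each $-$ or $+$ according to a fair coin. We write $I_n,Z_n,T_n$ for its parameters.
- Given $u_1^{i-1}$, the two states to be distinguished arise from $N$ copies of $W$ by a depth-$n$ binary tree of operations (3). The bits $a$ are parities of $u_1^{i-1}$, and $Z(W^{(i)})$ is the average fidelity of these pairs.

Wilde and Guha [8] extended the bound of [2] to these channels and left the complexity of decoding open; see also [10]. Hirche and Reeb [11] showed that block length $(1/\epsilon)^{O(\log1/\epsilon)}$ suffices for a gap $\epsilon$. Quantum polar codes combine one decoder for amplitudes with one for phases [12], [13]. These are known to be efficient when the states commute [12], and when decoding reduces to pure states [14]–[16]. Message passing for mixed states is studied in [17]. We know of no published protocol that approaches (1) for general states at a cost subexponential in the inverse gap.

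### C. Summary of results

Our main result is the following.

**Theorem 1.** *Fix $\alpha>0$ and $\beta<\frac12$. There are $\kappa>0$ and $c<\infty$ such that the following holds whenever $A,C,B$ have dimension at most $d\ge2$ and $N=2^n\ge c$. Every pure state $\psi$ has a redistribution protocol with*

- *at most $d^cN^{1+\alpha}$ gates,*
- *error at most $c\,2^{-N^\beta}\log d$, and*
- *qubit and net ebit rates within $cN^{-\kappa}\log d$ of (1).*

*The same protocol meets this error bound on every pure state whose marginal on $ACB$ is within $N^{-\alpha}$ of that of $\psi$ in trace norm.*

The last sentence allows us to handle arbitrary inputs.

**Theorem 2.** *For every finite-dimensional channel $\mathcal N$ and every $\alpha>0$, there is $\kappa>0$ such that $\mathcal N^{\otimes N}$ can be simulated within $O(N^{-\kappa})$ in diamond norm by sending $N\big(\frac12C_E(\mathcal N)+O(N^{-\kappa})\big)$ qubits. The simulation uses $O(N^{1+\alpha})$ gates and a shared entangled state of $O(N^{1+\alpha})$ qubits.*

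**Remark 1.** The proof gives a very small $\kappa$ and a very large $c$. The results are asymptotic, and we make no claim of practicality.

Section II restates the problem as one of decoding a classical source. Section III derives both theorems from that statement, and Section IV proves it. Section V lists open problems.

## II. Problem restatement

A *source* is a state $\sum_x|x\rangle\langle x|\otimes\rho_x$ of a bit $X$ and a quantum system $B$. Following [18], we take $N$ copies and put $U=X^NG_N$.

**Theorem 3.** *Fix $\alpha>0$ and $\beta<\frac12$. There are $\kappa>0$ and $c<\infty$ such that, for every source with $\dim B\le d$ and every $N=2^n\ge c$, there is a set $\mathcal F\subseteq[N]$ with $\big||\mathcal F|/N-H(X|B)\big|\le cN^{-\kappa}$ and the following properties.*

1. *For $i\notin\mathcal F$, $U_i$ can be estimated from $U_1^{i-1}$ and $B^N$ with error probability at most $2^{-N^\beta}$.*
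2. *A circuit of $d^cN^{1+\alpha}$ gates recovers $U$ from $U_{\mathcal F}$ and $B^N$ with error probability at most $2^{-N^\beta}$. It does so for every source within $N^{-\alpha}$ of the given one in trace norm.*

Decoders will be run coherently, in the standard way.

**Observation 1.** Consider a state $\sum_j\sqrt{p_j}\,|j\rangle|\theta_j\rangle$ and a circuit that guesses $j$ with average error $\epsilon$ without touching the first register. Run the circuit with its measurements deferred, copy the guess, and run the circuit backwards. The result has inner product $1-\epsilon$ with $\sum_j\sqrt{p_j}\,|j\rangle|\theta_j\rangle|j\rangle$, so it lies within $\sqrt{2\epsilon}$ of that state.

The square root is absorbed by applying Theorem 3 with a slightly larger $\beta$.

## III. Proof of the protocol part

The plan is to copy $C$ to Bob in the computational basis and then to erase Alice's copy. The use of amplitude and phase decoders comes from [12], [13], [19], coherent superdense coding from [20], and time reversal in redistribution from [21].

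### A. Copying a qubit

Let $C$ be a qubit, and write $\psi=\sum_x|x\rangle_C|\phi_x\rangle$. Let $X$ denote the value of $C$ in this basis, and put $\Psi=\sum_x|x\rangle_C|x\rangle_{C'}|\phi_x\rangle$. Since $\phi_x$ is pure,

$$H(XB)=H(XAR),\qquad H(XA)=H(XBR).\tag{5}$$

**Proposition 1.** *There is a unitary protocol that converts $\psi^{\otimes N}$ into $\Psi^{\otimes N}$, with $C'$ held by Bob. Up to $O(N^{-\kappa})$ per copy, Alice sends $\frac12[H(X|B)-H(X|BR)]$ qubits and consumes $\frac12[H(X|B)+H(X|BR)]$ ebits. The gate count, error and robustness are as in Theorem 1.*

*Proof.* Alice applies the CNOT circuit $|x\rangle\mapsto|xG_N\rangle$ to $C^N$. Write the result as $\sum_u|u\rangle|\phi_u\rangle$, and for $\mathcal S\subseteq[N]$ put

$$\psi_{\mathcal S}=\sum_u|u\rangle_C|u_{\mathcal S}\rangle_{C'}|\phi_u\rangle .$$

It suffices to go from $\psi_\emptyset$ to $\psi_{[N]}$, since each party can then undo the CNOT circuit.

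*Amplitudes.* Apply Theorem 3 to the source $(X,B)$ to get a set $\mathcal F$. By Observation 1, Bob alone can convert $\psi_{\mathcal F}$ into $\psi_{[N]}$.

*Phases.* Let $\mathsf Z$ be the phase flip. Consider the source in which $X'$ is uniform and Alice holds $\mathsf Z^{X'}\psi_{AC}\mathsf Z^{X'}$. By (5), its conditional entropy is

$$1+H(AC)-H(XA)=1-H(X|BR).$$

Applying $\mathsf Z^{x'}$ before the CNOT circuit is the same as applying $\mathsf Z^v$ after it, where $v=x'JG_NJ$. Apply Theorem 3 with the coordinates reversed, and let $\mathcal S$ be the complement of the resulting set. Then $|\mathcal S|/N=H(X|BR)+O(N^{-\kappa})$.

Alice can identify a uniform $w\in\{0,1\}^{\mathcal S}$ from $\mathsf Z^w\psi_\emptyset$: she applies random known phases outside $\mathcal S$ and decodes. Now

$$\psi_{\mathcal S}=2^{-|\mathcal S|/2}\sum_w(\mathsf Z^w\psi_\emptyset)\otimes|\tilde w\rangle_{C'},$$

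where $|\tilde w\rangle$ is the Hadamard basis. If Alice decodes $w$ coherently, undoes $\mathsf Z^w$, and applies Hadamard gates to her copy of $w$, she obtains $\psi_\emptyset\otimes\Phi^{\otimes|\mathcal S|}$. The inverse of this local unitary therefore creates $\psi_{\mathcal S}$ from $\psi_\emptyset$ and $|\mathcal S|$ ebits.

*Nesting.* We claim that $\mathcal S\subseteq\mathcal F$. Suppose $i\in\mathcal S\setminus\mathcal F$, and let $\theta$ be Alice's marginal of $\psi_{[i-1]}$.

By part 1 of Theorem 3 for amplitudes, Bob alone can bring $\psi_{[i-1]}$ close to $\psi_{[i]}$. Hence $\theta$ is close to a state invariant under $\mathsf Z_i$. On the other hand, $\theta$ is Alice's marginal of $\mathsf Z^v\psi_\emptyset$ averaged over $v_1^{i-1}$, with the other entries of $v$ zero. Part 1 for phases then says that $\theta$ and $\mathsf Z_i\theta\mathsf Z_i$ are almost perfectly distinguishable. For large $N$ this is a contradiction.

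*The protocol.* Alice creates $\psi_{\mathcal S}$ and copies the bits in $\mathcal F\setminus\mathcal S$ to Bob. Bob then completes the state. Superdense coding, controlled on the bits, copies two bits at the cost of one qubit and one ebit [20]. Up to rounding, the totals are $\frac12(|\mathcal F|-|\mathcal S|)$ qubits and $\frac12(|\mathcal F|+|\mathcal S|)$ ebits.

The error depends only on the error probabilities of the two decoders. Both sources are images of $\psi_{ACB}$ under fixed channels, so robustness follows from Theorem 3. ∎

### B. A time-reversal argument

*Proof of Theorem 1.* Let $C$ first be a qubit. Use Proposition 1 to reach $\Psi^{\otimes N}$, which is symmetric in $C$ and $C'$.

Next consider the intended final state, in which Bob holds $C$. Proposition 1 with the parties exchanged leads from it to $\Psi^{\otimes N}$. Run that protocol backwards. Qubits now travel from Alice to Bob, at rate $\frac12[H(X|A)-H(X|AR)]$, and ebits are produced at rate $\frac12[H(X|A)+H(X|AR)]$. By (5),

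$$H(X|B)-H(X|AR)=H(C|B),\qquad H(X|A)-H(X|BR)=H(C|A).$$

The two stages together therefore have the rates (1).

In general, embed $C$ in $\lceil\log d\rceil$ qubits and move them one at a time. The errors add. So do the rates, which sum to (1) because

$$\sum_jH(C_j|BC_{<j})=H(C|B),\qquad\sum_jH(C_j|AC_{>j})=H(C|A).\qquad∎$$

### C. Arbitrary inputs

As in [6], [7], we use an embezzling state [22]. We also use the following bound [23]. Every permutation-invariant state of $m$ systems of dimension $d$ is at most $(m+1)^{d^2}\int\rho^{\otimes m}d\rho$, for a probability measure $d\rho$.

*Proof of Theorem 2.* Constants may depend on $\mathcal N$. Assume $\alpha\le\frac18$, and let $N=2^n$ and $M=2^{\lfloor n/2\rfloor}$. We first simulate $N+M$ uses.

Fix an isometric extension of $\mathcal N$ with output $C$ and environment $A$. It maps a purification of an input $\rho$ to a pure state $\psi_\rho$ on $ACR$. With $B$ trivial, (1) gives $Q\le\frac12C_E$ and $E=\frac12I(C;A)\ge0$.

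Choose $N^{O(\alpha)}$ states $\rho_j$ such that every input state is within $\frac12N^{-\alpha}$ of one of them. Let protocol $j$ be that of Theorem 1 for $\psi_{\rho_j}$, with $\beta=\frac14$. Its communication is one-way, so Alice can finish her part before Bob begins.

All these protocols can run on a supply of $\ell=O(N)$ ebits. Protocol $j$ turns $e_j$ of them into blank pairs. We may assume $e_j\ge0$, since any surplus is $O(N^{1-\kappa})$ and an ebit can be blanked by sending one qubit.

The parties share the switch settings of a network that applies a uniformly random permutation. With $K=\lceil N^{1+\alpha}\rceil$, they also share

$$\Xi=K^{-1/2}\sum_{k=\ell}^{\ell+K-1}|k\rangle|k\rangle\otimes\Phi^{\otimes k}\otimes|00\rangle^{\otimes(\ell+K-k)} .$$

They proceed as follows.

1. Alice permutes the inputs. She coherently applies a fixed informationally complete measurement to the first $M$ of them and computes the index $j$ of the nearest estimate.
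2. She applies the isometric extension to the other $N$ inputs. Controlled on $j$, she runs her part of protocol $j$ on the first $\ell$ ebits of $\Xi$.
3. She sends the message, padded to a fixed length. She also sends $j$ and the $M$ sampled systems with their ancillas.
4. Bob runs his part of protocol $j$. He undoes the estimation, applies $\mathcal N$ to the sample, and undoes the permutation.

As the last action of their parts of protocol $j$, both parties move the $e_j$ blank pairs to the end of the register and subtract $e_j$ from $k$. If protocol $j$ is exact, this leaves a state $\Xi_j$ with $\langle\Xi|\Xi_j\rangle=1-e_j/K$.

Replace each protocol $j$ by its intended action. For a fixed permutation, this changes the final vector by a vector of squared norm $\operatorname{Tr}\sigma\Delta$. Here $\sigma$ is the permuted input and $\Delta$ is a fixed operator with $0\le\Delta\le4$.

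For $\sigma=\rho^{\otimes(N+M)}$, Hoeffding's inequality gives $\|\rho-\rho_j\|_1\le N^{-\alpha}$ except with probability $2^{-\Omega(N^{1/4})}$. Theorem 1 then gives $\operatorname{Tr}\sigma\Delta\le2^{-\Omega(N^{1/4})}$. By the bound of [23], the same holds for every input after averaging over the permutation.

Next replace each $\Xi_j$ by $\Xi$. The branches $j$ are orthogonal, so this costs at most $\sqrt{2\ell/K}=O(N^{-\alpha/2})$. Now only the estimation registers depend on $j$. Bob therefore restores the sample exactly, and the channel applied is $\mathcal N^{\otimes(N+M)}$.

The sample adds $O(\sqrt N)$ qubits of communication. The gate count is $N^{1+O(\alpha)}$, and we may decrease $\alpha$. A general length $N'$ splits greedily into $O(\log N')$ blocks of the above form, each longer than $\sqrt{N'}$, and $O(\sqrt{N'})$ systems that are sent uncoded. ∎

## IV. Proof of the decoding part

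The central step is an efficient test for the pairs that arise in polar decoding.

**Proposition 2.** *Let $(\rho_0,\rho_1)$ be obtained from a pair of $d$-dimensional states by a depth-$n$ binary tree of operations (3), and let $\eta\in(0,1)$. There is a circuit of $\mathrm{poly}(2^n,d,1/\eta)$ gates that distinguishes $\rho_0$ from $\rho_1$ with average error at most $Z(\rho_0,\rho_1)+\eta$. The polynomial is universal, and the bits $a$ may be supplied as inputs.*

Section IV-A reduces Theorem 3 to this proposition. Sections IV-B and IV-C construct a normalization of the states in the tree. Sections IV-D and IV-E turn it into a circuit.

### A. A reduction argument

We need two estimates on the rate of polarization. They follow the two-stage pattern of [2]–[4].

**Lemma 1.** *Let $z_{m+1}$ equal $z_m^2$ or $2z_m$ according to fair coins. For $\beta<\frac12$ there is $\kappa>0$ such that $P(z_n>2^{-2^{\beta n}})=O(\sqrt{z_0}+2^{-\kappa n})$.*

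*Proof.* Choose $K\ge2$ with $\beta-\log(1-1/K)<\frac12$. While $z_m\le\frac14$, $\sqrt{z_m}$ is a supermartingale. So $z_m$ ever exceeds $2^{-K}$ with probability at most $2^{K/2}\sqrt{z_0}$.

If it does not, each step either doubles $-\log z_m$ or multiplies it by at least $1-1/K$. With $s$ doublings, $\log(-\log z_n)\ge s+n\log(1-1/K)$. Hoeffding's inequality for $s$ finishes the proof. ∎

**Lemma 2.** *For every binary channel, $P(Z_n\le4^{-n})\ge I(W)-O(2^{-\kappa n})$, with absolute constants.*

*Proof.* Let $S_m=\min(Z_m,T_m)$, which is at most $2^{-1/2}$ by (2). By (4), one branch gives $S_{m+1}\le S_m^2$ and the other gives $S_{m+1}\le\min(2S_m,2^{-1/2})$. On $(0,2^{-1/2}]$, the function

$$\tfrac12\big[s^{1/4}+\min(2,\,2^{-1/2}/s)^{1/4}\big]$$

is increasing up to $s=2^{-3/2}$ and convex in $\log s$ afterwards. Its values at $2^{-3/2}$ and $2^{-1/2}$ are below $0.981$. Thus $E[S_m^{1/4}]\le0.981^m$, and $P(S_m>2^{-m/20})\le0.99^m$. By (2),

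$$I(W)=E[I_m]\le P(Z_m\le2^{-m/20})+0.99^m+\sqrt2\cdot2^{-m/40}.$$

Take $m=\lfloor n/2\rfloor$ and apply Lemma 1, with $\beta=\frac14$, to the remaining steps. ∎

*Proof of Theorem 3, given Proposition 2.* Let $N=N_0N_1$ with $N_0=2^{\lfloor\gamma n\rfloor}$, for a small $\gamma>0$. Arrange $X^N$ in $N_0$ rows and $N_1$ columns. Applying $G_{N_0}$ to each column gives an array $\tau$. Applying $G_{N_1}$ to each row of $\tau$ gives $U$, read row by row.

*Columns.* The decoder draws a uniform bit $y$ for each position. Then $X\oplus y$ is the uniform input, and $(y,B)$ the output, of the binary channel

$$\sigma_u=\sum_x|u\oplus x\rangle\langle u\oplus x|\otimes\rho_x ,$$

which has $I=1-H(X|B)$. Proposition 2 with $\eta=N_0^{-2}$ gives a test for entry $i$ of a column of $\tau$, given the earlier entries.

Declare row $i$ *good* if this test errs with probability at most $2N_0^{-2}$, and *bad* if it errs with probability more than $4N_0^{-2}$. The remaining rows may be assigned either way. By Lemma 2, the fraction of bad rows is at most $H(X|B)+O(N_0^{-\kappa})$.

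Each test is made projective by using fresh ancillas, measuring the output bit, and running the circuit backwards. Consider the experiment in which the tests for good rows are applied in order, each supplied with the true earlier entries. For projectors $\Pi_i$ and a state $\rho$, Gao's bound [24] is

$$1-\operatorname{Tr}(\Pi_m\cdots\Pi_1\rho\Pi_1\cdots\Pi_m)\le4\sum_i\operatorname{Tr}(1-\Pi_i)\rho .$$

So some test in a given column errs with probability at most $16/N_0$. For a source within $N_0^{-2}$ of the given one, this probability is at most $p=17/N_0$. In this experiment the columns are independent and identically distributed.

*Rows.* In a good row, the test errors form an i.i.d. vector $e$ with $P(e_j=1)\le p$. Known entries of that row of $U$ reveal the corresponding entries of $eG_{N_1}$. We recover the other entries by min-sum successive cancellation, with all initial messages equal to 1.

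Sign each message $\lambda$ so that positive means correct. Initially $\lambda=(-1)^{e_j}$. When earlier decisions are correct, the two recursions act on independent copies by

$$\lambda^+=\lambda+\lambda',\qquad\lambda^-=\operatorname{sgn}(\lambda\lambda')\min(|\lambda|,|\lambda'|).$$

Put $z=E[p^{\lambda/2}]$. Initially $z\le2\sqrt p$. The first recursion squares $z$. The second at most doubles it, since $p^{\lambda^-/2}\le p^{\lambda/2}+p^{\lambda'/2}$. A decision errs with probability at most $P(\lambda\le0)\le z$.

Fix $\beta'\in(\beta,\frac12)$. Let $\mathcal F$ consist of the bad rows, together with the positions in good rows at which the process of Lemma 1, started at $2\sqrt p$, exceeds $2^{-N_1^{\beta'}}$. By Lemma 1, $|\mathcal F|/N\le H(X|B)+O(N^{-\kappa'})$ for some $\kappa'>0$. Add indices if necessary to obtain the matching lower bound.

The decoder processes the rows in order. Until its first wrong decision it coincides with the above experiment. Its error probability is therefore at most $N2^{-N_1^{\beta'}}$, and the same analysis gives part 1. It uses $N\,\mathrm{poly}(dN_0)+O(N\log^2N)$ gates. Taking $\gamma$ small enough gives all the stated bounds. ∎

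**Remark 2.** The set of good rows is the only ingredient that is not explicit. A quantum computer can find it in polynomial time by sampling the tests.

### B. Gauges

A classical decoder keeps its messages bounded by dividing by a normalizing factor. We replace that factor by the outcome of a coherent measurement. The measurement need only be roughly right, because the following description of a state is exact for any choice of it.

**Definition 1.** A *gauge* on a system is an isometry $V$ into a larger space, together with an integer-valued observable $L$ on that space. Its *weight* is $t=\operatorname{Tr}V^\dagger2^{-L}V$. The *likelihood operator* of a state $\rho$ is

$$\Lambda=2^{L/2}V\rho V^\dagger2^{L/2}.$$

One may think of $L$ as a code length and of $t$ as its Kraft sum. Note that $\Lambda\ge0$ and $\operatorname{Tr}2^{-L}\Lambda=1$.

We wish to keep both $t$ and $\Lambda$ bounded. This requires control of the entries of $\Lambda$ between distant values of $L$. Let $P_l$ be the spectral projectors of $L$. For an operator $O$, put

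$$O(\omega)=\sum_lP_{l+\omega}OP_l,\qquad\Gamma(O)=\sum_{\omega\ge0}(1+\omega)\,O(\omega)\otimes\langle\omega| .$$

We call $O(\omega)$ a *shell* of $O$. The auxiliary register holding $\omega$ is truncated where all shells vanish.

Since $\Lambda(-\omega)=\Lambda(\omega)^\dagger$,

$$\Lambda=\Gamma(\Lambda)\sum_{\omega\ge0}\frac{|\omega\rangle}{1+\omega}+\Big(\Gamma(\Lambda)\sum_{\omega\ge1}\frac{|\omega\rangle}{1+\omega}\Big)^\dagger,\qquad\text{so}\quad\|\Lambda\|\le3\|\Gamma(\Lambda)\|.\tag{6}$$

The *product* of two gauges is $(V\otimes V',L+L')$. Its weight is $tt'$, and the likelihood operator of $\rho\otimes\rho'$ is $\Lambda\otimes\Lambda'$.

**Lemma 3.** *Write $\Gamma=\Gamma(\Lambda)$ and $\Gamma'=\Gamma(\Lambda')$. Then*

$$\Gamma(\Lambda\otimes\Lambda')=(\Gamma\otimes\Gamma')\Theta_1+(\Gamma\otimes1)\Theta_2(1\otimes\Gamma'^\dagger)+(1\otimes\Gamma')\Theta_2(\Gamma^\dagger\otimes1),\tag{7}$$

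*where the following operators act on the auxiliary registers:*

$$\Theta_1=\sum_{i,j\ge0}\frac{1+i+j}{(1+i)(1+j)}|i,j\rangle\langle i+j|,\qquad\Theta_2=\sum_{\omega\ge0,\,r\ge1}\frac{1+\omega}{(1+r)(1+\omega+r)}|\omega+r\rangle\langle\omega,r| .$$

*In particular, $\|\Gamma(\Lambda\otimes\Lambda')\|\le5\|\Gamma\|\|\Gamma'\|$.*

*Proof.* Shell $\omega\ge0$ of $\Lambda\otimes\Lambda'$ is $\sum_{i+j=\omega}\Lambda(i)\otimes\Lambda'(j)$. The three terms of (7) collect the cases $i,j\ge0$, then $j<0$, then $i<0$.

The columns of $\Theta_1$ are orthogonal, and its entries are at most $\frac1{1+i}+\frac1{1+j}$. Hence $\|\Theta_1\|\le2\pi/\sqrt6<2.6$. The rows of $\Theta_2$ are orthogonal, so $\|\Theta_2\|\le(\pi^2/6-1)^{1/2}<1$. ∎

### C. A renormalization argument

Taking a product multiplies the weights and enlarges $\Gamma$. We now repair both with a bounded number of operations. Throughout, $k$ is a sufficiently large absolute constant.

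A *formula* is a tree whose leaves carry operators, called *atoms*, and whose other vertices perform addition, multiplication or inversion. Adjoints, and tensor products with the identity, can be pushed to the leaves.

**Lemma 4.** *Let $(V,L)$ be a gauge of weight $t$ in which a pair of states has $\|\Gamma(\Lambda_u)\|\le5$ for $u=0,1$. There is an isometry $F$, appending a register $j\in\{-3k,\dots,k\}$, such that the gauge $(FV,L+j)$ satisfies*

$$t'\le2^{-k}t+9k^3,\qquad\|\Gamma(\Lambda'_u)\|\le1\quad(u=0,1).$$

*Moreover, $F$ and $\Gamma(\Lambda_u')$ are given by formulas of bounded size in $\Gamma(\Lambda_0)$, $\Gamma(\Lambda_1)$, and explicit operators on the $\omega$ and $j$ registers. Every vertex of these formulas has a value of bounded norm.*

*Proof.* Let $\Gamma_u^{\rm far}$ be the part of $\Gamma(\Lambda_u)$ with $\omega>4k$, and put

$$D=\sum_u\Big[k^3\Lambda_u(0)+4^k\,\Gamma_u^{\rm far}\Gamma_u^{{\rm far}\,\dagger}\Big].$$

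Then $D$ commutes with $L$, and $0\le D\le10k^3+50\cdot4^k\le8^k$.

Although distant shells carry a large coefficient in $D$, they contribute little to its weighted trace. Indeed, for $\Lambda=\Lambda_u$,

$$\operatorname{Tr}2^{-L}\Lambda(\omega)\Lambda(\omega)^\dagger=2^{-\omega}\sum_l2^{-l}\|P_{l+\omega}\Lambda P_l\|_2^2\le2^{-\omega}\operatorname{Tr}2^{-L}\Lambda^2\le15\cdot2^{-\omega},$$

where the last step uses (6). Hence

$$\operatorname{Tr}2^{-L}D\le2k^3+30\cdot4^k\sum_{\omega>4k}(1+\omega)^22^{-\omega}\le3k^3.\tag{8}$$

*The measurement.* We measure $-\log D$ roughly. Put $R_j=(1+\mathrm i\,2^jD)^{-1}$, and define

$$F_j=(1-R_j)\prod_{-3k\le m<j}R_m\quad(j<k),\qquad F_k=\prod_{-3k\le m<k}R_m .$$

Since $|R_j|^2+|1-R_j|^2=1$, the map $F=\sum_j|j\rangle\otimes F_j$ is an isometry. It commutes with $L$.

On an eigenvector of $D$ with eigenvalue $x$, let $p_j=|F_j|^2$ and $y_j=2^jx$. Then $p_j\le y_j^2$ for $j<k$, and $p_j\le4/y_j^2$ for $j>-3k$. Also $y_{-3k}\le1$. Splitting the first sum below at $y_j=2$ and the second at $y_j=1$, we obtain

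$$x\sum_j2^jp_j\le2+4=6,\qquad\sum_j2^{-j}p_j\le2^{-k}+x+2x.\tag{9}$$

*The weight.* By (9), the inequality $VV^\dagger\le1$, and (8),

$$t'\le\operatorname{Tr}V^\dagger2^{-L}(2^{-k}+3D)V\le2^{-k}t+9k^3 .$$

*The likelihood operators.* Put $Y_j=2^{j/2}|j\rangle\otimes F_j$ and $Y=\sum_jY_j$. Then $\Lambda'_u=Y\Lambda_uY^\dagger$. We have $\|Y\|\le2^{k/2}$, and $\|YDY^\dagger\|\le6$ by (9).

Fix $u$ and drop it from the notation. The term $Y_j\Lambda(\omega)Y_{j'}^\dagger$ lies in shell $\omega+j-j'$ of the new gauge, so

$$\Gamma(\Lambda')=\sum_{j,j'}Y_j\Big[\sum_{\omega\ge j'-j}(1+\omega+j-j')\,\Lambda(\omega)\otimes\langle\omega+j-j'|\Big]Y_{j'}^\dagger.\tag{10}$$

Since $|j-j'|\le4k$, no term with $\omega<-4k$ occurs. We bound the other terms in two groups.

First let $|\omega|\le4k$. Since $Y\Lambda Y^\dagger$ is positive and $Y$ commutes with $L$,

$$\|Y\Lambda(\omega)Y^\dagger\|\le\|Y\Lambda(0)Y^\dagger\|\le6/k^3 .$$

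The sum $O$ of these $8k+1$ operators has no new shell above $8k$. Therefore $\Gamma(O)\Gamma(O)^\dagger\le(8k+1)^2(OO^\dagger)(0)$, and $\|\Gamma(O)\|\le6(8k+1)^2/k^3$.

Next let $\omega>4k$. For fixed $j,j'$, this part of the bracket in (10) is $\Gamma^{\rm far}$ times a weighted shift of norm at most 2. By the choice of $D$, $\|Y_j\Gamma^{\rm far}\|^2\le6\cdot4^{-k}$. These terms contribute at most $2\sqrt6\,(4k+1)^22^{-k/2}$ in total.

Both bounds tend to zero as $k$ grows, so $\|\Gamma(\Lambda')\|\le1$ for large $k$.

*The formulas.* The bracket in (10) is $\Gamma(\Lambda)$ times an explicit weighted shift, plus at most $4k$ negative shells. Each negative shell is a multiple of the adjoint of a column of $\Gamma(\Lambda)$. The operators $D$ and $F$ are also expressions of bounded size in the $\Gamma(\Lambda_u)$. The only inverses are the $R_j$, which have norm at most 1. ∎

Call a gauge *normal* for a pair if $t\le2^{k-1}$ and $\|\Gamma(\Lambda_u)\|\le1$ for $u=0,1$.

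**Corollary 1.** *The pair in Proposition 2 has a normal gauge with $\|L\|=O(2^n\log 2d)$. The operators $V,\Lambda_0,\Lambda_1$ are given by formulas of depth $O(n+\log2d)$, in which all values have norm bounded by an absolute constant.*

*Proof.* At a leaf take $V=1$ and $L=0$, so that $t=d$ and $\Gamma(\Lambda_u)=\sigma_u\otimes\langle0|$. After $\lceil\log d\rceil$ applications of Lemma 4 the gauge is normal.

At any other vertex, take the product of the normal gauges of the children. Its weight is at most $4^{k-1}$. Each state in (3) is a convex combination of products, so Lemma 3 gives $\|\Gamma(\Lambda_u)\|\le5$. Lemma 4 then gives a normal gauge, since $2^{k-2}+9k^3\le2^{k-1}$.

Each step adds a bounded amount to the depth of the formulas. The bits $a$ enter only as scalar atoms $a$ and $1-a$. Finally, (6) recovers $\Lambda_u$ from $\Gamma(\Lambda_u)$. ∎

### D. From formulas to circuits

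A circuit *block-encodes* $O$ if $O$ is the corner of its unitary obtained by fixing ancillas to zero. We use the following facts from [25].

- Products and linear combinations of block-encoded operators can be block-encoded, with normalizations that multiply and add, respectively.
- An explicit $m\times m$ contraction can be block-encoded with $\mathrm{poly}(m)$ gates.
- If the nonzero singular values of $O$ are at least $1/K$, its pseudoinverse divided by $2K$ can be block-encoded to accuracy $\zeta$ with $O(K\log(K/\zeta))$ uses of $O$.
- If $f$ is an even real polynomial bounded by 1 on $[-1,1]$, then $f(|O|)$ can be block-encoded with $\deg f$ uses of $O$.

Using these facts one vertex at a time would square the normalization at every product. We instead linearize the whole formula, in the manner of [26], and invert once.

**Lemma 5.** *Suppose a formula has depth $h\ge1$ and all its values have norm at most $K\ge2$. Suppose each atom divided by $K$ is block-encoded with at most $g$ gates on at most $g$ qubits. Then the value of the formula can be block-encoded, with normalization $K^{O(h)}$ and accuracy $\zeta$, using $\mathrm{poly}(K^h,g,\log\frac1\zeta)$ gates.*

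*Proof.* Let $O_v$ be the value at vertex $v$. Give $v$ two unknown vectors $x_v,y_v$. Denoting its children by $v'$ and $v''$, impose the following equations.

- At a leaf, $y_v=O_vx_v$.
- At a sum, $x_{v'}=x_v$, $x_{v''}=x_v$, and $y_v=y_{v'}+y_{v''}$.
- At a product $O_{v'}O_{v''}$, $x_{v''}=x_v$, $x_{v'}=y_{v''}$, and $y_v=y_{v'}$.
- At an inverse, $y_{v'}=x_v$ and $y_v=x_{v'}$.

Add the equation $x_{\rm root}=\xi$. This is a square system. Its matrix $\mathbf M$ has $O(2^h)$ nonzero blocks, each an atom or an identity up to sign.

Suppose $\|\xi\|\le1$ and each equation is violated by a vector of norm at most 1. If the children of $v$ satisfy $\|y-Ox\|\le e$, then inspection of the three cases gives

$$\|y_v-O_vx_v\|\le(K+1)(e+K+1).$$

Working upwards from the leaves, all these discrepancies are $K^{O(h)}$. The input to a child of $v$ has norm at most $K(\|x_v\|+1)+K^{O(h)}$. Working downwards from the root, all unknowns have norm $K^{O(h)}$.

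Thus $\mathbf M$ is invertible and $\|\mathbf M^{-1}\|=K^{O(h)}$. The value of the formula is a block of $\mathbf M^{-1}$. Pad the blocks with zeros to a common size, block-encode $\mathbf M$ as a sum, and take the pseudoinverse. ∎

In Corollary 1 the atoms are explicit matrices of dimension $\mathrm{poly}(2^n,d)$, tensored with identities. Hence $V,\Lambda_0,\Lambda_1$ have block-encodings of polynomial size and normalization, to any inverse-polynomial accuracy.

### E. The test

*Proof of Proposition 2.* Take the gauge of Corollary 1 and a number $\delta\in(0,1)$. Put

$$A_0=V\rho_0V^\dagger,\qquad A_1=V\rho_1V^\dagger,\qquad A_2=\delta2^{-L},\qquad\Sigma=A_0+A_1+A_2 .$$

Our test decides 0 according to the operator

$$\Pi=V^\dagger\Sigma^{-1/2}A_0\Sigma^{-1/2}V .$$

This is the square-root measurement with one added hypothesis.

*Error.* We use the bound of Barnum and Knill [27], and include a short derivation. The block matrix $\mathbf G=(A_i^{1/2}A_j^{1/2})_{ij}$ has square root $(A_i^{1/2}\Sigma^{-1/2}A_j^{1/2})_{ij}$. Apply the Powers–Størmer inequality $\|\sqrt{\mathbf G}-\sqrt{\mathbf G'}\|_2^2\le\|\mathbf G-\mathbf G'\|_1$ [28], with $\mathbf G'$ the block diagonal of $\mathbf G$. It gives

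$$\sum_{i\ne j}\operatorname{Tr}A_i\Sigma^{-1/2}A_j\Sigma^{-1/2}\le\sum_{i\ne j}\|A_i^{1/2}A_j^{1/2}\|_1 .$$

The left side is at least twice the average error of $\Pi$. On the right, the pair $(0,1)$ gives $Z(\rho_0,\rho_1)$. For $u=0,1$,

$$\|A_u^{1/2}A_2^{1/2}\|_1\le\sqrt\delta\,\|\rho_u^{1/2}\|_2\,\|V^\dagger2^{-L/2}\|_2=\sqrt{\delta t}.$$

So the average error is at most $Z(\rho_0,\rho_1)+2\sqrt{\delta t}$. Take $\delta=2^{-k-3}\eta^2$, which makes the second term at most $\eta/2$.

*Implementation.* We have $\Pi=V^\dagger\Omega^\dagger\Lambda_0\Omega V$, where $\Omega=2^{-L/2}\Sigma^{-1/2}$. Put $\hat\Lambda=\Lambda_0+\Lambda_1+\delta$, so that $\Sigma=2^{-L/2}\hat\Lambda2^{-L/2}$ and $\delta\le\hat\Lambda\le7$. For real $s$, define

$$a_s=(1+e^{2s}2^L)^{-1/2},\qquad b_s=e^s2^{L/2}a_s .$$

These are explicit diagonal contractions, since $L$ is the sum of the registers $j$, and $a_s^2+b_s^2=1$. The identity $\Sigma^{-1/2}=\frac2\pi\int e^s(\Sigma+e^{2s})^{-1}ds$ becomes

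$$\Omega=\frac2\pi\int_{-\infty}^{\infty}a_s\big(a_s\hat\Lambda a_s+b_s^2\big)^{-1}b_s\,ds .$$

The operator being inverted lies between $\delta$ and $7$. The integrand is $O(\delta^{-2})$-Lipschitz in $s$, and its norm is at most $\delta^{-1}2^{\|L\|/2}e^{-|s|}$. A Riemann sum with $\mathrm{poly}(\|L\|,1/\delta,1/\zeta)$ terms therefore approximates $\Omega$ within $\zeta$.

It follows that a circuit of polynomial size block-encodes $\tilde\Pi/\nu$, where $\|\tilde\Pi-\Pi\|\le\zeta$ and $\nu$ is polynomial. By Jackson's theorem, there is an even polynomial $f$ of degree $O(\nu/\zeta^2)$, bounded by 1, that is within $\zeta$ of $\min(\nu|x|,1)^{1/2}$ on $[-1,1]$.

Run the block-encoding of $f(|\tilde\Pi|/\nu)$, and decide 0 if its ancillas return to zero. Since $\big\||\tilde\Pi|-\Pi\big\|\le\|\tilde\Pi^\dagger\tilde\Pi-\Pi^2\|^{1/2}$, this implements $\Pi$ within $O(\sqrt\zeta)$. Take $\zeta$ to be a small multiple of $\eta^2$.

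All the bounds are uniform in the bits $a$, so one circuit controlled on these bits serves for all their values. ∎

This completes the proofs of Theorems 1–3.

## V. Open problems

At a gap $\epsilon$, our protocols spend $\mathrm{poly}(1/\epsilon)+O(\log^2N)$ gates per copy. Classical polar codes need only $O(\log1/\epsilon)$ operations per symbol. Our decoder recomputes the lower levels of the tree many times, whereas a classical decoder stores them. We do not know whether $N\,\mathrm{polylog}\,N$ gates are compatible with a polynomial gap for general mixed states.

Two smaller questions concern the form of the results. The good rows are found by quantum sampling, and it would be useful to have a classical polynomial-time construction. Also, the error in Theorem 2 is only polynomially small, because of the shared state $\Xi$. The best trade-off between simulation error and circuit size remains to be determined.
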